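\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{The boundary problem for CR manifolds of arbitrary codimension and application to the Hartogs--Bochner extension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{defin}{Definition}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemme}{Lemma}
\newtheorem{corol}{Corollary}
\newenvironment{demo}{\noindent{\em Proof.}}{\hfill$\Box$\par\medskip}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\maketitle
\begin{center}{\bf Abstract.}\end{center}
We prove a Harvey--Lawson theorem for CR manifolds which are not maximally complex. A compact oriented CR submanifold of $\C^N$ of CR dimension $m\geq1$ and CR codimension $d$, real analytic or minimal, bounds a real chain of finite mass in an immersed complex manifold of dimension $m+d$ and of finite volume. This gives a Hartogs--Bochner theorem in every codimension.

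\section{Introduction}
\noindent{\it 1.1 CR submanifolds -}
A smooth submanifold $M$ of $\C^N$ is {\it CR} if the complex dimension $m$ of $T_aM\cap JT_aM$ does not depend on $a\in M$. We write $\dim M=2m+d$ and call $m$ the {\it CR dimension} and $d$ the {\it CR codimension}. The spaces $E_a=T_aM+JT_aM$ form a complex vector bundle $E$ of rank
$$p=m+d.$$
$M$ is {\it generic} if $p=N$ and {\it maximally complex} if $d=1$. A linear map $\pi:\C^N\to\C^p$ which is injective on $E_a$ sends a neighborhood of $a$ in $M$ onto a generic submanifold, and the inverse map is CR. If $M$ is real analytic, it lies in a unique germ of $p$-dimensional complex manifold, its {\it complexification}.

\medskip
\noindent{\it 1.2 Minimality and wedges -}
$M$ is {\it minimal} if it contains no germ of submanifold of smaller dimension and of the same CR dimension. For a generic $M'\subset\C^p$, a {\it wedge at $a$ in the direction $v$} is a set
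$$\{b+tw;\ b\in M'\mbox{ near }a,\ w\in\C^p\mbox{ near }v,\ 0<t<\epsilon\}.$$
If $M'$ is minimal, there is at each point a wedge to which all continuous CR functions on $M'$ extend holomorphically (Tumanov \cite{Tu}). The directions of such wedges form a convex cone (Ayrapetian--Henkin \cite{AH}). After shrinking the wedge, the extension of a smooth CR function is smooth up to the edge \cite{BER}. A minimal $M\subset\C^N$ is therefore locally the edge of a piece of $p$-dimensional complex manifold. We shall continue these pieces analytically as far as possible.

\medskip
\noindent{\it 1.3 Configurations -}
Fix a set $\mathcal A$, possibly empty. An {\it element} is a locally closed $p$-dimensional complex submanifold $V$ of $\C^N$ together with a family $(f_\alpha)_{\alpha\in\mathcal A}$ of meromorphic functions on $V$. The germs of elements form a complex manifold, which is Hausdorff by the identity principle.
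\begin{defin}\rm
A {\it configuration} is a connected component $X$ of the manifold of germs of elements.
\end{defin}
This is the analytic configuration of Weierstrass. It carries a holomorphic immersion $\iota:X\to\C^N$ and global meromorphic functions $f_\alpha$. Norms and volumes on $X$ are those induced by $\iota$. In general $\iota$ is not proper and $X$ is not Stein (compare \cite{GR}).

\medskip
\noindent{\it 1.4 Chains -}
A {\it chain} in an open set $Y\subset X$ is a countable sum $T=\sum a_j\sigma_j$ of smooth oriented simplices of $Y$ of the same dimension, with
$$a_j\in\R,\qquad \sum|a_j|\vol(\sigma_j)<\infty .$$
A {\it cycle} is a finite sum of smooth simplices, with integer coefficients and without boundary. We say that a cycle $\gamma$ {\it bounds} $T$ if $\int_Td\varphi=\int_\gamma\varphi$ for every smooth form $\varphi$ on $X$ such that $\varphi$ and $d\varphi$ are bounded on $Y$. When $\iota(Y)$ is bounded, this implies $\partial(\iota_*T)=\iota_*\gamma$ in $\C^N$. So $T$ has no boundary at the infinity of $X$.

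\medskip
\noindent{\it 1.5 The boundary problem -}
After the work of Wermer on curves \cite{We}, Harvey and Lawson \cite{HL} proved that a compact oriented maximally complex submanifold of $\C^N$ with $m\geq1$ bounds a holomorphic chain. This was extended to rectifiable boundaries by Dinh \cite{Di} and studied in projective and K\"ahler manifolds by Dolbeault--Henkin \cite{DH} and Sarkis \cite{Sa}. For $d=2$, Dolbeault, Tomassini and Zaitsev \cite{DTZ} filled manifolds made of one-parameter families of compact maximally complex cycles. A survey is given in \cite{Do}.

Applied to graphs, the boundary problem gives the extension of CR and CR-meromorphic functions. Dinh and Sarkis \cite{DS} pointed out that this method did not seem available for $d\geq2$. They replaced it locally by a removability theorem in wedges, which Merker and Porten \cite{MP} later proved for globally minimal manifolds. Here we solve the global problem in every codimension.

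\medskip
\noindent{\bf Main theorem}
{\it Let $M$ be a compact, connected, oriented, smooth CR submanifold of $\C^N$, of CR dimension $m\geq1$ and CR codimension $d\geq1$. Suppose that $M$ is real analytic or minimal. Then there exist a configuration $X$ of dimension $m+d$, an open set $Y\subset X$ of finite volume with $\iota(Y)$ bounded, and a chain $T$ in $Y$ such that
$$\partial(\iota_*T)=[M].$$}

The simplices of $T$ have CR dimension at least $m+1$. For $d=1$ we recover the Harvey--Lawson theorem for these manifolds. For $d\geq2$ the coefficients of $T$ are real, and we do not know whether they can be taken to be integers.

The CR dimension is the right one: the boundary of a chain in a $p$-dimensional complex manifold annihilates all forms of holomorphic degree $>p$. The hypothesis $m\geq1$ cannot be dropped. Indeed, $w_1\cdots w_p\,dz_1\wedge\cdots\wedge dz_p$ is closed on every $p$-dimensional complex manifold, and its integral on the torus $\{|z_j|=1,\ z_jw_j=1\}\subset\C^{2p}$ is not zero.

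For $d\geq2$ one cannot expect a closed subvariety in place of $Y$. Following Osgood's classical example, take
$$M=\{(z,wz,e^wz);\ z\in\C^2,\ w\in\C,\ |z|=|w|=1\}\subset\C^6,$$
so that $m=1$ and $p=3$. Suppose that $M$ lies in a closed analytic subset $V$ of a pseudoconvex open set. By Hartogs' theorem, $V$ contains the corresponding points with $|z|\leq1$. Since $w$ and $e^w$ are algebraically independent, the homogeneous parts of the equations of $V$ at $0$ vanish on $\{(z,az,bz);\ a,b\in\C\}$. Hence $\dim V\geq4$.

The main theorem is deduced from the following analogue of the theorem of Andreotti and Frankel \cite{AF}.

\begin{theo}
Let $X$ be a configuration of dimension $p$ and $\gamma$ a cycle of dimension $k$ in $X$, with $p<k<2p$. Then $\gamma$ bounds a chain in an open set $Y\subset X$ of finite volume such that $\iota(Y)$ is bounded.
\end{theo}

Infinite chains are needed, since $H_k(X,\R)$ need not vanish. Because the set $\mathcal A$ is arbitrary, we also obtain a Hartogs--Bochner theorem.

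\begin{corol}
If $M$ is minimal, one can choose $X$ in the main theorem so that every continuous CR function on $M$ extends holomorphically to $X$. If $M$ is real analytic and $V$ is a representative of its complexification, one can choose $X$ so that every meromorphic function on $V$ continues meromorphically from a neighborhood of $M$ to $X$.
\end{corol}

The manifold $X$ becomes Stein when the ramification divisor of a projection is removed. But $\gamma$ meets this divisor, and we have no control on the ramification far from $\gamma$. We therefore pass to the total space of the anticanonical bundle, where the divisor has a global equation. There we show that the hull of a compact set has finite volume, and is compact up to a set of small capacity. This is related to the finiteness theorems of Bishop \cite{Bi}. We then apply the $L^2$ estimate of Donnelly--Fefferman \cite{DF} and Gromov \cite{Gr} to a cusp metric of the kind used by Ohsawa \cite{Oh} on singular spaces. The extra dimension costs nothing when $m\geq2$ (section 3). When $m=1$ it brings us to the middle degree, which is treated in section 4.

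\section{The anticanonical bundle}
We normalize $d^c$ by $dd^c\log|t|=\delta_0$ on $\C$, and write psh for plurisubharmonic. We use the Monge--Amp\`ere operator of \cite{BT}. The Chern--Levine--Nirenberg inequalities, Richberg's theorem and H\"ormander's estimate can be found in \cite{De}. The letters $C$ and $c$ denote positive constants, which never depend on the parameters $A$, $B$, $n$ below.

\medskip
\noindent{\it 2.1 The unramified part -}
Let $X$ be a configuration. Order the coordinates so that $dz=dz_1\wedge\cdots\wedge dz_p$ does not vanish identically on $X$. Put
$$\lambda=-\log|dz|\geq0,\qquad S=\{\lambda<\infty\}\subset X,$$
where $|dz|$ is the modulus of $dz$ on a unit tangent $p$-vector. Then $z=(z_1,\dots,z_p)$ makes $S$ a connected Riemann domain over $\C^p$.

\begin{lemme}
$S$ is Stein. It has a continuous psh exhaustion function $\phi$ such that $\phi-\lambda$ is bounded above on every compact subset of $X$.
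\end{lemme}
\begin{demo}
By the Oka--Levi theorem (see \cite{JP}), the envelope of holomorphy $\widetilde S$ of $S$ is Stein and every meromorphic function on $S$ extends to it. The extensions of $\iota$ and of the $f_\alpha$ define a germ of element at each point of $\widetilde S$. This gives a map $\widetilde S\to S$ over $\C^p$, inverse to the natural map. So $S=\widetilde S$.

Let $\delta$ be the boundary distance of $S$, so that $-\log\delta$ is psh. On a compact subset of $X$, the inverse function theorem gives $\delta\geq c|dz|^2$.

Let $(g_j)$ be an orthonormal basis of the holomorphic functions on $S$ which are $L^2$ for $e^{-2|z|^2}$ times the Lebesgue measure of $\C^p$. The forms $g_j\,dz$ are locally $L^2$ on $X$, so they extend holomorphically to $X$, and $\sum|g_j\,dz|^2$ converges locally uniformly on $X$. Choose $c_j\to\infty$ so slowly that $\sum c_j|g_j\,dz|^2$ still converges locally uniformly. Set
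$$G=\sum c_j|g_j|^2,\qquad \phi=\tfrac12\max\big(\log G,\,-\log\delta,\,|z|^2\big).$$
Only the exhaustion property remains to be checked. Let $y_n$ leave every compact subset of $S$, with $z(y_n)$ bounded and $\delta(y_n)\geq\epsilon>0$. The balls $B(y_n,\epsilon/3)$ also leave every compact set, so $g_j(y_n)\to0$ for each $j$ by the mean value inequality. Now correct a cut-off function of this ball by H\"ormander's estimate, with the weight $|z|^2+2p\log|z-z(y_n)|$. We get holomorphic functions of bounded norm, equal to $1$ at $y_n$. Hence $\sum_j|g_j(y_n)|^2\geq c$, and $G(y_n)\to\infty$.
\end{demo}

\noindent{\it 2.2 The hull of a compact set -}
Let $L$ be the total space of $\Lambda^pT^{1,0}X$. It has dimension
$$q=p+1.$$
Let $\Pi:L\to X$ be the projection. Functions and forms on $X$ are pulled back to $L$ without change of notation. For $\xi\in L$, put
$$h(\xi)=dz(\xi),\qquad\psi=\log|h|,\qquad s=\log|\xi|,\qquad H=\{h=0\}.$$
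Then $s=\psi+\lambda$, and $(\Pi,h)$ identifies $L\setminus H$ with the Stein manifold $S\times\C^*$, on which $\psi$ is pluriharmonic. The natural map $L\to\C^N\times\Lambda^p\C^N$ is a holomorphic immersion. So $s$ is psh and $|\iota|^2+|\xi|^2$ is strictly psh on $L$. On $L\setminus H$, the form $dd^cs=dd^c\lambda$ is the pull-back of a smooth form on $X$.

Fix a compact set $K\subset X$ and an open set $U$ with $K\subset U\Subset X$. By the maximum principle we can choose $R$ with $\sup_U|\iota|<R<\sup_X|\iota|$. Set
$$b_0=\max(\phi+\psi,\ s+1,\ |\iota|-R),\qquad \Omega=\{\xi\in L\setminus H;\ b_0<0\}.$$
This open set is Stein, and $\psi\leq s<-1$ on it. The function
$$\rho=\frac{|\iota|^2+|\xi|^2}{R^2+1}-1$$
takes values in $[-1,0]$ on $\Omega$. For a constant $A_0\geq1$, put
$$P=\{\Pi(\xi)\in K,\ s\leq-A_0\},\qquad P'=\{\Pi(\xi)\in U,\ s<2-A_0\}.$$
Then $P$ is compact and $P\subset P'\Subset L$. By lemma 1, $\phi+\psi\leq s+C$ over $U$. We can thus fix $A_0$ so large that $b_0\leq-c_0<0$ on $P'\setminus H$. Let $b=\max(b_0/c_0,-1)$. This psh function equals $-1$ on $P'\setminus H$. Since $\phi$ is an exhaustion,
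\begin{equation}\label{compact}
\{b\leq-\epsilon,\ \psi\geq-A\}\mbox{ is compact in }\Omega\mbox{ for all }\epsilon,A>0.
\end{equation}

\begin{prop}
There is a continuous psh function $u$ on $\Omega$, invariant under the rotations of the fibers, with $b\leq u\leq0$ and $u=-1$ on $P\setminus H$, such that
$$\int_{\{u<-1/2\}}|\psi|\,(dd^cv)^q\leq C$$
for all continuous psh functions $v:\Omega\to[0,1]$, with $C$ independent of $v$.
\end{prop}
\begin{demo}
Let $\chi:L\to[0,1]$ be continuous, rotation invariant, equal to $1$ on $P$ and with compact support in $P'$. Let $u$ be the upper envelope of the psh functions $\leq-\chi$ on $\Omega$. It is psh and rotation invariant, and $b\leq u\leq-\chi$.

We show that $u$ is continuous. Let $0<\epsilon<1$ and $Z=\{b\leq-\epsilon,\ \psi\geq-2/\epsilon\}$. As $\Omega$ is Stein, $u$ is a decreasing limit of smooth psh functions \cite{FN}. By (\ref{compact}), one of them, $u'$, satisfies $u'\leq-\chi+\epsilon$ on $Z$. On the boundary of $Z$ we have $u'+\epsilon\psi-2\epsilon<b$. So the function $w$, equal to $\max(u'+\epsilon\psi-2\epsilon,b)$ on $Z$ and to $b$ elsewhere, is continuous and psh, and $w\leq-\chi$. Hence $u+\epsilon\psi-2\epsilon\leq w\leq u$ on $Z$. Letting $\epsilon\to0$ gives the continuity.

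By balayage, $(dd^cu)^q=0$ outside $\supp\chi$. Being bounded, $u$ extends across $H$ to a psh function on $P'$. As $\psi$ is psh on $L$, the Chern--Levine--Nirenberg inequality gives
$$I:=\int_\Omega|\psi|\,(dd^cu)^q<\infty .$$
Put $v_\epsilon=(v-2)/4+\epsilon\psi$ and $\tilde u=\max(u,v_\epsilon)$. By (\ref{compact}), $\tilde u-u$ has compact support in $\Omega$. So $(dd^c\tilde u)^q-(dd^cu)^q$ is $dd^c$ of a current with compact support. Since $|\psi|=-\psi$ is pluriharmonic on $\Omega$,
$$4^{-q}\int_{\{u<v_\epsilon\}}|\psi|\,(dd^cv)^q\leq\int_\Omega|\psi|\,(dd^c\tilde u)^q=I.$$
As $\epsilon$ decreases to $0$, the sets $\{u<v_\epsilon\}$ increase, and their union contains $\{u<-1/2\}$.
\end{demo}

\begin{corol}
The open set $Y_0=\Pi(\{u<-1/2\})\subset X$ has finite volume.
\end{corol}
\begin{demo}
The fibers of $\Omega$ are punctured discs. On each of them $u$ is bounded, radial and subharmonic, hence increasing in $\psi$. So $Y_0$ is the increasing union of the open sets $Y_A=\{y;\ (y,e^{-A})\in\{u<-1/2\}\}$, and $\{u<-1/2\}$ contains $Y_A\times\{0<|h|<e^{-A}\}$. Apply proposition 1 to a fixed multiple of $|\iota|^2+e^{\psi/A}$. On each fiber, $\int_{\psi<-A}|\psi|\,dd^ce^{\psi/A}\geq1/e$. Therefore $\vol(Y_A)\leq C$.
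\end{demo}

\noindent{\it 2.3 A complete metric -}
Apply Richberg's theorem to $u+\rho/16$ and add $\rho/16+3/4$. We obtain a smooth function $r$ on $\Omega$ with
$$dd^cr\geq\tfrac1{16}dd^c\rho,\qquad u+\tfrac12\leq r\leq u+\tfrac78 .$$
Let $D=\{r<0\}$. Then $D\subset\{u<-1/2\}$, $|r|\leq1/2$ on $D$, and $r\leq-1/8$ on $P\setminus H$. We equip $D$ with the K\"ahler form
$$\omega=dd^c\Phi,\qquad\Phi=-\log(-r)-\log(-\psi)-\log(-s).$$
Norms on $D$ always refer to $\omega$. For a negative psh function $f$, we have $dd^c(-\log(-f))=dd^cf/|f|+df\wedge d^cf/f^2$. Hence
\begin{equation}\label{grad}
|dr|\leq C|r|,\qquad|d\psi|\leq C|\psi|,\qquad|ds|\leq C|s|,\qquad|d\Phi|\leq C .
\end{equation}
By (\ref{compact}), the function $\ell=\log(-\psi)-\log(-r)$ exhausts $D$. Its gradient is bounded, so $\omega$ is complete. Moreover $\omega\geq c\,dd^c\rho/|r|$. So a $j$-form $\varphi$ of norm at most $1$ for $dd^c\rho$ satisfies
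\begin{equation}\label{forms}
|\varphi|^2\leq C|r|^j .
\end{equation}
The same bound holds for a form of norm at most $1$ on $X$.

\begin{lemme}
We have $\displaystyle\int_D|r|^{q+1}\omega^q<\infty$, and $\displaystyle\int_{\{\ell\leq n\}}|r|^q\omega^q\leq Cn$ for $n\geq1$. In particular $P\setminus H$ has finite volume for $\omega$.
\end{lemme}
\begin{demo}
Cover $D$ by the sets
$$D_{A,B}=D\cap\{A\leq|\psi|\leq2A,\ B\leq|s|\leq2B\},$$
where $A\geq B\geq1$ are powers of $2$. Let $v=e^r+e^{\psi/A}+e^{s/B}$ and $\sigma=dd^cv$. The functions $v$ are psh and uniformly bounded on $\Omega$. On $D_{A,B}$ we have $\omega\leq C\sigma/|r|+dr\wedge d^cr/r^2$, hence
$$|r|^q\omega^q\leq C\big(\sigma^q+|r|^{-1}dr\wedge d^cr\wedge\sigma^{q-1}\big).$$
Since $dr\wedge d^cr\leq C\sigma$, proposition 1 bounds the first integral over $D_{A,B}$ by $C/A$.

For the second integral, let $g$ be the convex function which vanishes for $t\leq-1$ and satisfies $g''(t)=1/|t|$ on $[-1,-e^{-n}]$ and $g''=0$ elsewhere. Then $g(r)/n$ is psh on $\Omega$ with values in $[0,2]$. On $\{\ell\leq n\}$ we have $r\leq-e^{-n}$, so $|r|^{-1}dr\wedge d^cr\leq dd^cg(r)$. Proposition 1, applied to a fixed multiple of $v+g(r)/n$, gives the bound $Cn/A$ over $D_{A,B}$. Finally, $\sum_{A\geq B}1/A$ is finite.
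\end{demo}

We shall use the following theorem of Donnelly--Fefferman and Gromov (\cite{Gr}, theorem 1.4.A).

\begin{lemme}
Let $\Sigma$ be a complete K\"ahler manifold whose K\"ahler form is $dd^c\Phi$, with $|d\Phi|$ bounded. Let $\alpha$ be a smooth closed $L^2$ form on $\Sigma$. Suppose that $\deg\alpha\neq\dim_\C\Sigma$, or that $\alpha$ is orthogonal to the $L^2$ harmonic forms. Then $\alpha=d\beta$ with $\beta$ smooth and $\|\beta\|\leq C\|\alpha\|$, where $C$ depends only on $\dim\Sigma$ and $\sup|d\Phi|$.
\end{lemme}
It applies to $D$ and, with a uniform constant, to the closed complex submanifolds of $D$.

\section{The case of CR dimension at least two}
Let $\gamma$ be as in theorem 1. By de Rham regularization, $\gamma=\eta+\partial T_0$, where $\eta$ is a smooth closed form of degree $2p-k$ and $T_0$ is a normal current, both with compact support. We apply section 2 to a compact set $K$ which contains these supports in its interior.

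Fix a smooth increasing function $\kappa$, equal to $-1$ on $]-\infty,-4]$ and to $0$ on $[-3,\infty[$. Fix also a smooth function $\theta:\R\to[0,1]$, equal to $1$ on $]-\infty,1]$ and to $0$ on $[2,\infty[$. For $A\geq A_0$, put
$$\tau_A=d\big(\kappa(s/A)\,d^cs\big),\qquad\eta_A=\eta\wedge\tau_A .$$
Near the zero section $\tau_A=-dd^cs$. So $\tau_A$ extends to a smooth closed form on $L$, whose integral on each fiber is $1$. The form $\eta_A$ is closed and supported in $P$, and $\Pi_*\eta_A=\eta$. By (\ref{forms}) and lemma 2, $\eta_A\in L^2(D)$.

\begin{prop}
Suppose that $\eta_{A_0}=d\beta$ with $\beta$ smooth and in $L^2(D)$. Then there are smooth forms $\beta_n$ with compact support in $Y_0$ such that $(\beta_n)$ converges in $L^1(X)$ and $d\beta_n\to\eta$ in $L^1(X)$.
\end{prop}
\begin{demo}
Let $\theta_n=\theta(\ell/n)$ and $\beta_n=\Pi_*(\theta_n\beta)$. We estimate $L^1$ norms by testing against forms $\varphi$ of norm at most $1$ on $X$. Note that $k\geq q$.

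If $\deg\varphi=k+1$, then $\|\varphi\|_{L^2(D)}\leq C$ by (\ref{forms}) and lemma 2. Hence
$$\|\beta_n-\beta_{n'}\|_{L^1(X)}\leq C\|(\theta_n-\theta_{n'})\beta\|_{L^2(D)},$$
and $(\beta_n)$ converges. Next,
$$d\beta_n=\Pi_*(\theta_n\eta_{A_0})+\Pi_*(d\theta_n\wedge\beta).$$
The first term tends to $\eta$ in $L^1$ by dominated convergence. For the second we take $\deg\varphi=k$. Since $|d\theta_n|\leq C/n$, lemma 2 gives
$$\Big|\int_Dd\theta_n\wedge\beta\wedge\varphi\Big|\leq\frac Cn\,\|\beta\|\Big(\int_{\{\ell\leq2n\}}|r|^q\omega^q\Big)^{1/2}\leq\frac C{\sqrt n}.$$
\end{demo}

\begin{corol}
The conclusion of proposition 2 holds if $k\geq p+2$.
\end{corol}
\begin{demo}
The degree of $\eta_{A_0}$ is $2q-k<q$, so lemma 3 applies.
\end{demo}

\section{The case of CR dimension one}
We now suppose that $k=p+1=q$. The form $\eta_{A_0}$ has middle degree, and we must show that it is orthogonal to the harmonic forms. We move it far into the cusp, where it can be compared with a form carried by the level sets of $h$. These level sets have dimension $p$, so $k$ is not their middle degree. The following estimate makes the comparison possible.

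\begin{lemme}
Let $v:P'\setminus H\to[0,1]$ be psh, $A\geq A_0$ and $B\geq1$. The mass of $(dd^cv)^q$ on $(P\setminus H)\cap\{s\leq-A,\ 1+\lambda\geq B\}$ is at most $C/(AB)$, with $C$ independent of $v$.
\end{lemme}
\begin{demo}
The function $v$ extends to a psh function on $P'$. Cover $K$ by finitely many closed coordinate balls $V_1$, each contained in an open coordinate ball $V\Subset U$. We take them so small that $L$ has a fiber coordinate $t$ over $V$ with $|s-\log|t||<1/2$. Let $\Delta=\{\log|t|<3/2-A_0\}$, so that $V\times\Delta\subset P'$. Over $V_1$ our set is contained in $Z_1\times Z_2$, where
$$Z_1=V_1\cap\{1+\lambda\geq B\},\qquad Z_2=\{\log|t|\leq1/2-A\}.$$
Up to a bounded function, $-\lambda$ is the logarithm of the modulus of a nonzero holomorphic function. By the Chern--Levine--Nirenberg inequality, the relative capacity of $Z_1$ in $V$ is at most $C/B$. That of $Z_2$ in $\Delta$ is at most $C/A$. By B{\l}ocki \cite{Bl}, the relative capacity of $Z_1\times Z_2$ in $V\times\Delta$ is the product of these two capacities.
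\end{demo}

For $A\geq A_0$, put
$$\tau'_A=\frac1A\,\kappa'(\psi/A)\,d\psi\wedge d^c\psi,\qquad\eta'_A=\theta(\lambda/A)\,\eta\wedge\tau'_A .$$
The form $\tau'_A$ is the pull-back by $h$ of a smooth probability measure $\nu_A$ on the annulus $\{-4A\leq\log|h|\leq-3A\}$. Since $s=\psi+\lambda$, the form $\eta'_A$ has compact support in $Q\cap\{\lambda\leq2A\}$, where
$$Q=(P\setminus H)\cap\{-4A\leq s\leq-A\}.$$

\begin{lemme}
We have $\displaystyle\int_{Q\cap\{\lambda\leq2A\}}|d\lambda|^2\omega^q\leq C$ and $\|\eta_A-\eta'_A\|_{L^2(D)}\leq C$.
\end{lemme}
\begin{demo}
For a power $B\geq1$ of $2$, let $Q_B=Q\cap\{B\leq1+\lambda\leq2B\}$. On this set $r\leq-1/8$, $|s|$ is comparable to $A$, and $|\psi|$ is comparable to $A+B$. Thus, on $Q_B$,
$$\omega\leq C\,dd^c\big(e^r+e^{s/A}+e^{\psi/(A+B)}\big).$$
As $dd^c\lambda$ is a smooth form on $X$, the function $e^{-\lambda/B}+C_1\rho$ is psh on $P'\setminus H$ for a fixed large $C_1$. On $Q_B$ we have
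$$d\lambda\wedge d^c\lambda\leq CB^2\,dd^c\big(e^{-\lambda/B}+C_1\rho\big).$$
All these potentials are uniformly bounded. Lemma 4 gives
\begin{equation}\label{QB}
\int_{Q_B}\omega^q\leq\frac C{AB},\qquad\int_{Q_B}(\lambda^2+|d\lambda|^2)\,\omega^q\leq\frac{CB}A .
\end{equation}
Summing over $B\leq3A$ proves the first assertion.

Write $\eta_A-\eta'_A=\kappa(s/A)\,\eta\wedge dd^cs+\Psi$, where
$$\Psi=\frac1A\,\eta\wedge\big[\kappa'(s/A)\,ds\wedge d^cs-\theta(\lambda/A)\,\kappa'(\psi/A)\,d\psi\wedge d^c\psi\big].$$
The first term is uniformly bounded and supported in $P$, so it is bounded in $L^2(D)$. The form $\Psi$ is supported in $Q$. Where $\lambda\geq2A$, (\ref{grad}) gives $|\Psi|\leq CA$. Where $\lambda\leq2A$, we have $|ds|+|d\psi|\leq CA$, $ds-d\psi=d\lambda$ and
$$|\kappa'(s/A)-\theta(\lambda/A)\,\kappa'(\psi/A)|\leq C\lambda/A,$$
so $|\Psi|\leq C(\lambda+|d\lambda|)$. By (\ref{QB}),
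$$\|\Psi\|^2\leq C\sum_{B\geq A}\frac AB+C\sum_{B\leq3A}\frac BA\leq C .$$
\end{demo}

\begin{prop}
The form $\eta_{A_0}$ is orthogonal to the $L^2$ harmonic forms on $D$. Hence the conclusion of proposition 2 also holds for $k=p+1$.
\end{prop}
\begin{demo}
Since $D$ is complete, the Hodge star of an $L^2$ harmonic form is closed. So it suffices to show that $\int_D\eta_{A_0}\wedge\alpha=0$ for every smooth closed $q$-form $\alpha\in L^2(D)$. Let $\epsilon_A$ be the $L^2$ norm of $\alpha$ on $\{\psi\leq-A\}$. It tends to $0$ as $A\to\infty$.

Up to sign, $\eta_A-\eta_{A_0}$ is the differential of $(\kappa(s/A)-\kappa(s/A_0))\,\eta\wedge d^cs$. This form is smooth on $L$ and supported in $P$, hence it belongs to $L^2(D)$. Stokes' formula with the cut-off functions $\theta(\ell/n)$ gives $\int\eta_{A_0}\wedge\alpha=\int\eta_A\wedge\alpha$. The form $\eta_A-\eta'_A$ is supported in $\{\psi\leq-A\}$. By lemma 5,
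\begin{equation}\label{first}
\Big|\int_D\eta_{A_0}\wedge\alpha-\int_D\eta'_A\wedge\alpha\Big|\leq C\epsilon_A .
\end{equation}

Let $\Sigma_t=D\cap\{h=t\}$, a closed submanifold of $D$ of dimension $p$. We have $\tau'_A\leq CA\,\omega$. So for every measurable function $f\geq0$,
\begin{equation}\label{fubini}
\int d\nu_A(t)\int_{\Sigma_t}f\,\omega^p=\int_Df\,\tau'_A\wedge\omega^p\leq CA\int_{D\cap\supp\tau'_A}f\,\omega^q .
\end{equation}
Restriction to $\Sigma_t$ does not increase the pointwise norm of a form. Hence, for $\nu_A$-almost every $t$, the restriction of $\alpha$ to $\Sigma_t$ is a closed $L^2$ form of degree $p+1$. By lemma 3, it equals $d\alpha_t$ with $\|\alpha_t\|\leq C\|\alpha\|_{L^2(\Sigma_t)}$.

For these $t$, the form $\theta(\lambda/A)\,\eta$ has compact support in $\Sigma_t$, contained in $Q\cap\{\lambda\leq2A\}$. Integrating by parts on $\Sigma_t$, we get
$$\Big|\int_{\Sigma_t}\theta(\lambda/A)\,\eta\wedge\alpha\Big|\leq\frac CA\,\|d\lambda\|_{L^2(\Sigma_t\cap Q\cap\{\lambda\leq2A\})}\,\|\alpha\|_{L^2(\Sigma_t)} .$$
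We integrate with respect to $\nu_A$, and use the Cauchy--Schwarz inequality, (\ref{fubini}) and lemma 5. This gives
$$\Big|\int_D\eta'_A\wedge\alpha\Big|\leq\frac CA\cdot\sqrt A\cdot\sqrt A\,\epsilon_A=C\epsilon_A .$$
We combine this with (\ref{first}) and let $A\to\infty$. The last assertion follows from lemma 3.
\end{demo}

\noindent{\it Proof of theorem 1.}
Let $Y$ be the union of $Y_0$ and of the interior of $K$. It has finite volume by corollary 2, and $|\iota|<R$ on $Y$. By corollary 3 and proposition 3, we have the forms $\beta_n$ of proposition 2. Let $T'=T_0\pm\lim\beta_n$, with the sign given by Stokes' formula. This is a current of finite mass carried by $Y$. Since $d\beta_n\to\eta$ in $L^1$, we have
$$\langle T',d\varphi\rangle=\int_\gamma\varphi$$
whenever $\varphi$ and $d\varphi$ are bounded on $Y$.

It remains to replace $T'$ by a sum of simplices. Take a partition of unity on $Y$, subordinate to charts which distort lengths by a factor at most $2$. It splits $T'$ into flat chains $T'_i$ with compact supports and summable masses. By \cite[4.1.14 and 4.1.23]{Fe}, a flat chain of finite mass is the sum of a real polyhedral chain of almost the same mass, a boundary, and a flat chain of arbitrarily small mass. We apply this to $T'_i$, then to the remainder, and so on. We obtain a chain $T_i$ with $\partial T_i=\partial T'_i$, for which $\sum|a_j|\vol(\sigma_j)$ is at most a fixed multiple of the mass of $T'_i$. Then $\gamma$ bounds $\sum T_i$.\hfill$\Box$

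\medskip
\noindent{\it Proof of the main theorem and of corollary 1.}
Put $k=\dim M=p+m$, so that $p<k<2p$. If $M$ is real analytic, let $\mathcal A$ be the set of meromorphic functions on a representative $V$ of its complexification. Taking germs lifts $M$ to a cycle in a configuration $X$, and theorem 1 applies.

Suppose now that $M$ is minimal, and let $\mathcal A$ be the set of continuous CR functions on $M$. We first push $M$ into a configuration. Let $a\in M$, let $\pi$ be as in 1.1, and let $g$ be the local inverse of $\pi|_M$. Call $v\in E_a$ {\it admissible} if all the $f\circ g$, $f\in\mathcal A$, extend holomorphically to a common wedge at $\pi(a)$ in the direction $\pi(v)$.

The coordinates belong to $\mathcal A$. So $g$ then has a holomorphic extension $\tilde g$, smooth up to the edge on a smaller wedge, with $\pi\circ\tilde g=\mathrm{id}$ and $d\tilde g(\pi(a))=(\pi|_{E_a})^{-1}$. The image of $\tilde g$, with the extended functions, is an element. For another projection $\pi'$, the map $\pi'\circ\tilde g$ is the restriction of a local diffeomorphism. So it maps the wedge biholomorphically onto a set which contains a wedge in the direction $\pi'(v)$. Thus admissibility does not depend on $\pi$. By boundary uniqueness, two elements obtained in this way coincide on a smaller wedge in the direction $v$.

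The admissible vectors form an open subset of $E$. By 1.2, its fibers are nonempty and convex. A partition of unity gives a smooth admissible section $\mu$ of $E$. Extend $\tilde g$ smoothly across the edge. For small $t\geq0$, the implicit function theorem gives a unique $\zeta$ near $\pi(a)$ such that the orthogonal projection of $\tilde g(\zeta)-a$ on $E_a$ equals $t\mu(a)$. It is smooth in $(t,a)$, and
$$\zeta=\pi(a)+t\,\pi(\mu(a))+O(t^2).$$
So $\zeta$ lies in the wedge for small $t>0$. Put $F(t,a)=\tilde g(\zeta)$. Using a finite covering of $M$, we find $t_0>0$ such that this point and the germ of element at this point do not depend on the local choices for $0<t\leq t_0$.

We obtain a smooth map $F:[0,t_0]\times M\to\C^N$ with $F(0,a)=a$. For $t>0$ it lifts to a smooth map $\widetilde F$ into a configuration $X$. Each $f\in\mathcal A$ defines a function on $X$ whose value at $\widetilde F(t,a)$ tends to $f(a)$ as $t\to0$. To ensure that these functions have no poles, we define $X$ here with holomorphic elements only. Lemma 1 is the only place where the definition of $X$ was used, and its proof is unchanged.

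Let $\gamma=\widetilde F(t_0,\cdot)_*[M]$ and $\Gamma=\widetilde F_*(]0,t_0]\times M)$. The current $\Gamma$ is a chain, and $\partial(\iota_*\Gamma)=\iota_*\gamma-[M]$. By theorem 1, $\gamma$ bounds a chain $T_1$ in an open set of finite volume and bounded image. We add to this set a neighborhood of the image of $\widetilde F$ with the same two properties. Then $T=T_1-\Gamma$ is the required chain.\hfill$\Box$

\medskip
When $d=1$, the current $T_1$ is an integrable function on $X$. Its boundary $\gamma$ has integer coefficients, so $T_1$ is constant modulo $\mathbb Z$. It vanishes on the nonempty open set $\{|\iota|>R\}$, so it takes integer values. Hence $\iota_*T$ is a rectifiable current of bidimension $(p,p)$ with boundary $[M]$. By the structure theorem \cite{Al}, it is a holomorphic chain outside $M$. This is the conclusion of Harvey and Lawson.

\end{document}
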